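# Serre weight conjectures for ramified unitary groups of even rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the weight part of Serre's conjecture for definite unitary groups of any even rank $n\ge 4$ which are ramified at $p$. Here $F/F^+$ is a CM extension, $p$ splits completely in $F^+$, and every place of $F^+$ above $p$ ramifies in $F$, so that Serre weights are representations of products of copies of $\mathrm{Sp}_n(\mathbb F_p)$. Let $\bar r$ be a modular Galois representation which satisfies the Taylor–Wiles condition and is tame and sufficiently generic above $p$. We show that its modular weights are exactly those predicted by Lin's extension of the Gee–Herzig–Savitt recipe to tamely ramified groups.

## 1. Introduction

The weight part of Serre's conjecture asks for the mod $p$ coefficient systems in which a given system of Hecke eigenvalues occurs. When the associated Galois parameter is tame at $p$, Herzig [Her09] proposed an explicit answer for $\mathrm{GL}_n$, and Gee–Herzig–Savitt [GHS18] extended it to unramified groups.

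The conjecture is known for $\mathrm{GL}_2$ under Taylor–Wiles hypotheses [GLS15]. For generic tame parameters it has been proved for $\mathrm{GL}_n$ over unramified fields by Le–Le Hung–Levin–Morra [LLLM23], for $\mathrm{GSp}_4$ by Lee [Lee23], and for the unramified unitary group of rank 2 by Kozioł–Morra [KM22]. More recently, Bhatt–Gee–Kisin [BGK26] have given a formulation for unramified groups without genericity.

For a ramified group, the root system governing Serre weights differs from the one governing Hodge–Tate weights. Lin [Lin23] has proposed a recipe for tamely ramified groups, modelled on the case of $\mathrm{GL}_n$ over a ramified field [LLLM22]. This article proves Lin's conjecture for generic parameters of ramified unitary groups over $\mathbb Q_p$ of even rank $n\ge4$. (We understand that the ramified case of rank 2 has been studied by Kozioł and Morra, and we make no claim about it.)

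To state the result, write $n=2m$. Let $F/F^+$ be a CM extension, and let $\mathbf G$ be the unitary group of a totally definite hermitian space of dimension $n$, quasi-split at all finite places. Given $\bar r:\Gamma_F\to \mathrm{GL}_n(\overline{\mathbb F}_p)$, let $\mathrm W_{\rm mod}(\bar r)$ be the set of weights in which $\bar r$ is modular on $\mathbf G$ (§7.1), and let $\mathrm W^?(\bar r)$ be the predicted set (§4.2).

**Theorem 1.1** (Corollary 8.4). *Let $n=2m\ge4$. There is a non-zero polynomial $P\in\mathbb Z[X_1,\dots,X_m]$, depending only on $n$, with the following property. Suppose that $p$ splits completely in $F^+$, that each place of $F^+$ above $p$ ramifies in $F$, and that:*

- *$\bar r$ is modular;*
- *$\bar r|_{\Gamma_{F(\zeta_p)}}$ is irreducible; and*
- *$\bar r$ is tamely ramified and $P$-generic at each place above $p$.*

*Then*
$$\mathrm W^?(\bar r)=\mathrm W_{\rm mod}(\bar r).$$

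The inclusion $\mathrm W_{\rm mod}\subseteq \mathrm W^?$ is proved by the weight elimination method of [LLL19]. The opposite inclusion is harder, because in large rank most predicted weights are not accounted for by lifts induced from characters. We detect them through Frobenius slopes. If a weight is not modular, then a normalized $U_p$-operator is nilpotent mod $p$, so the slopes of certain automorphic lifts stay away from zero. By patching, the same bound holds on a component of a local deformation ring. This contradicts the following local result.

**Proposition 1.2** (Theorem 6.3). *Let $\bar\rho$ be a generic tame parameter of the ramified unitary group over $\mathbb Q_p$. Its tamely potentially crystalline deformation rings of bounded regular weight are zero or integral domains. On a non-zero ring of principal series type attached to a weight in $\mathrm W^?(\bar\rho)$, the normalized slope takes arbitrarily small values.*

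The first assertion adapts the local model method of [LLLM23] to a twisted loop group. As in [KM22], uniqueness of Kisin modules lets us carry the polarization from Galois representations to Kisin modules. The second assertion is the main new point. It says that a component of a deformed twisted affine Springer fibre contains every torus fixed point allowed by the Bruhat order. The analogue for $\mathrm{GL}_n$ is due to Boixeda Alvarez [BA19]. In our setting the eigenlines are coupled in pairs, and the relevant determinants can vanish for reasons of parity. We show that the Bruhat order excludes this vanishing.

As in [LLLM23], the polynomial $P$ is not explicit. We expect the method to extend to $p$ unramified in $F^+$, but do not carry this out. Odd rank and wildly ramified parameters are not treated.

Here is the plan of the article. Sections 2 and 3 set up the combinatorics of alcoves and types, and Section 4 describes $\mathrm W^?$. Section 5 studies local models, and Section 6 relates them to deformation rings. Weight elimination is proved in Section 7 and weight existence in Section 8.

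### 1.1. Notation

We write $\Gamma_L$ for an absolute Galois group and $I_L$ for an inertia group. The coefficient field $E/\mathbb Q_p$ has ring of integers $\mathcal O$, uniformizer $\varpi$ and residue field $\mathbb F$, and is enlarged when needed. The cyclotomic character $\varepsilon$ has Hodge–Tate weight $1$. Uniformizers correspond to geometric Frobenius elements, and all functors of $p$-adic Hodge theory are covariant.

We put $i'=n+1-i$ and $d=n(n-1)/2$. A quantity is *bounded*, or $O(1)$, if it is bounded in terms of $n$ alone. The prime $p$ is always large compared with $n$.

## 2. Group-theoretic constructions

In this section we fix the local group, two orders on its apartment, and the corresponding loop group.

### 2.1. The ramified unitary group

Let $K/\mathbb Q_p$ be ramified quadratic, with uniformizer $\varpi_K$ satisfying $\varpi_K^2\in\mathbb Q_p$. Fix an embedding $K\subset E$. Let $J$ be the antidiagonal matrix with $J_{ii'}=1$ for $i\le m$ and $J_{ii'}=-1$ for $i>m$. Set
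$$\mathbf U=\{g\in \mathrm{GL}_n(K):\bar g^{\top}Jg=J\},\qquad \mathcal K=\mathbf U\cap \mathrm{GL}_n(\mathcal O_K).$$
Then $\mathcal K$ is a special parahoric subgroup with reductive quotient $\mathrm{Sp}_n(\mathbb F_p)$.

Let $\mathfrak a=\{x\in\mathbb R^n:x_{i'}=-x_i\}\cong\mathbb R^m$. It contains the weight lattice $\mathbb Z^m$ of $\mathrm{Sp}_n$, the root lattice $Q$ of vectors with even sum, and the monoid $Q^+$ generated by the positive roots. Let $W$ be the Weyl group and $\widetilde W=\mathbb Z^m\rtimes W$. We write $t_\nu$ for translation by $\nu$, and $\bar g$ for the linear part of $g\in\widetilde W$.

A weight $h\in\mathbb Z^n$ of $\mathrm{GL}_n$ restricts to $\bar h\in\mathbb Z^m$, where $\bar h_i=h_i-h_{i'}$. Put
$$\eta=(n-1,\dots,1,0),\qquad \eta_0=(m,\dots,1),\qquad \delta=\bar\eta-\eta_0=(m-1,\dots,0).$$

### 2.2. Orders on the apartment

For a root $\alpha$ and $k\in\mathbb Z$, let $s_{\alpha,k}(x)=x-(\langle x,\alpha^\vee\rangle-k)\alpha$. We only compare points lying on no wall.

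- Write $x'\uparrow x$ if $x$ is obtained from $x'$ by reflections, each adding a positive multiple of a positive root.
- Write $x'\preceq x$ if $x'$ is obtained from $x$ by steps $v\mapsto s_{\alpha,k}(v)$ with $0\le k\le\langle v,\alpha^\vee\rangle$.

The order $\uparrow$ is invariant under integral translations. The relation $\preceq$ depends only on $W$-orbits, and is the Bruhat order on dominant alcoves. For dominant $x$, we have $x'\preceq x$ if and only if the dominant conjugate of $x'$ is $\uparrow x$, and then every conjugate is [Wan87]. For $g,g'\in\widetilde W$, the truth of $g(x)\preceq g'(x)$ depends only on the alcove of $x$.

**Lemma 2.1.**

1. *If $v_0\preceq x$ and $v_0\uparrow v$, then $v-\beta\preceq x$ for some $\beta\in Q^+$.*
2. *If $x$ is dominant, then $v\preceq x+\delta$ if and only if $v-\nu\preceq x$ for some weight $\nu$ of the Weyl module $W(\delta)$.*

*Proof.* (1) We induct on the number of reflections. Let $v=\beta+v_1$ with $\beta\in Q^+$ and $v_1\preceq x$, and suppose that $s_{\alpha,k}$ raises $v$, with $\alpha>0$. Put $k'=k-\langle\beta,\alpha^\vee\rangle\ge\langle v_1,\alpha^\vee\rangle$. Then
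$$s_{\alpha,k}(v)=\beta+s_{\alpha,k'}(v_1)=(\beta+k'\alpha)+s_\alpha(v_1).$$
The first expression has the required form if $k'\le0$, and the second if $k'\ge0$.

(2) Write $x=g(x_0)$ with $x_0$ in the base alcove. The points $\preceq x$ are the $g'(x_0)$ with $g'\le w_0g$. The elements $t_\nu w$, with $\nu$ a weight of $W(\delta)$, are those $\le w_0t_\delta$. The product of two lower Bruhat intervals is the interval below the Demazure product. That product is $w_0t_\delta g$, since $w_0t_\delta$ is maximal in its double coset and the lengths of $w_0,t_\delta,g$ add. ∎

### 2.3. The twisted loop group

A matrix $g(u)$ is *unitary* if $g(-u)^\top Jg(u)=J$. For $a\in\mathfrak a$, define a valuation on vectors and matrices of Laurent series by
$$v_a(u^ke_i)=k-a_i,\qquad v_a(u^kE_{ij})=k-a_i+a_j,$$
taking the minimum over the monomials which occur.

For $\nu\in\mathbb Z^m$, let $u^\nu=\mathrm{diag}(u^{\nu_1},\dots,u^{\nu_m},(-u)^{\nu_{m+1}},\dots,(-u)^{\nu_n})$. We lift $g=t_\nu w$ to the unitary matrix $\dot g=u^\nu\dot w$, where $\dot w\in \mathrm{Sp}_n(\mathbb Z)$ is monomial. Then $v_{g(a)}(\dot g\,\cdot)=v_a(\cdot)$.

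## 3. Representation theory

We index tame types by points of $\mathfrak a$, and express their reductions mod $p$ in these terms.

### 3.1. Types and genericity

Let $\mathfrak a_p=\{x\in\mathfrak a:px\in\widetilde Wx\}\subset\mathbb Z_{(p)}^m$. A point is *$N$-deep* if $x_i-x_j$ is at distance more than $N/p$ from $\mathbb Z$ for all $1\le i<j\le n$.

If $x\in\mathfrak a_p$ is $0$-deep, there is a unique $\tilde x=t_\mu w\in\widetilde W$ with $\tilde x(x)=px$, and $\tilde x$ determines $x$. Let $\sigma(x)$ be the irreducible Deligne–Lusztig representation $R_w(\mu)$ of $\mathrm{Sp}_n(\mathbb F_p)$ [GHS18, §9.2], inflated to $\mathcal K$. It depends only on $\widetilde Wx$. For $x=\lambda/(p-1)$ with $\lambda\in\mathbb Z^m$, deep or not, we take $\tilde x=t_\lambda$, and $\sigma(x)$ is the principal series induced from $\lambda$.

A statement holds *for generic $y$* if there is a non-zero $P\in\mathbb Z[X_1,\dots,X_m]$, depending only on $n$ and the bounds in force, such that it holds whenever $y\in\mathfrak a_p$ is bounded and $P(y)$ is a $p$-adic unit. We say $x$ is *near* $y$ if $x-y=O(1/p)$. We use the following facts freely.

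- A generic $y$ is $N$-deep for any prescribed $N$. Indeed, if $py=\mu+w(y)$ and $y$ is not $N$-deep, then some $\mu_i-\mu_j$ is congruent mod $p$ to a bounded integer, and $\mu\equiv-w(y)\bmod p$.
- Genericity passes from $y$ to $g(y)$ for bounded $g\in\widetilde W$. It also passes to any $x\in\mathfrak a_p$ near $y$, because $z=\tilde x^{-1}\tilde y$ is then bounded and $x\equiv z(y)\bmod p$.

### 3.2. Combinatorics of types and weights

The Serre weights of $\mathcal K$ are the self-dual modules $F(\lambda)$, with $\lambda$ a $p$-restricted weight of $\mathrm{Sp}_n$. For dominant $\xi\in\mathbb Z^n$, let $V_\xi$ be the algebraic representation of $\mathrm{GL}_{n/\mathcal O}$ of highest weight $\xi$. Modulo $\varpi$, the group $\mathcal K$ acts on it through $\mathrm{Sp}_n(\mathbb F_p)$. We write $\mathrm{JH}$ for the set of Jordan–Hölder factors of a reduction mod $\varpi$.

For generic $x$ and an algebraic representation $V$ of $\mathrm{Sp}_n$ with bounded weights $\nu$, we have the standard identity in the Grothendieck group
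$$V\otimes\overline{\sigma(x)}=\sum_\nu\overline{\sigma(x_\nu)},\qquad \tilde x_\nu=t_\nu\tilde x. \tag{3.1}$$

**Proposition 3.1.** *Let $x$ be generic. Then $F(\lambda)\in \mathrm{JH}(\sigma(x))$ if and only if some $x'\in\widetilde Wx$ satisfies*
$$px'-\lambda-\eta_0\preceq x'-\eta_0 .$$
*Such an $x'$ is near $\lambda/p$.*

*Proof.* Put $a=(\lambda+\eta_0)/p$. By Jantzen's formula, in the form [GHS18, Prop. 10.1.8], $F(\lambda)$ occurs if and only if some $x_1\in\widetilde Wx$ has $\tilde x_1=t_{\mu_1}w_1$ with $\mu_1/p\preceq a-\eta_0$.

In that case write $\mu_1/p=g(a)$ and set $x'=g^{-1}(x_1)$. Then
$$\bar g(px'-\lambda-\eta_0)=px_1-\mu_1=w_1g(x').$$
So $x'$ is near $a$ and lies in the same alcove, which gives $g(x')\preceq x'-\eta_0$.

Conversely, suppose $px'-\lambda-\eta_0=g(x')\preceq x'-\eta_0$. Comparing norms shows that $x'$ is near $a$, and $x_1=g(x')$ has $\mu_1=pg(a)$. ∎

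In particular, if $\lambda/p$ is near a generic point, then
$$F(\lambda)\in \mathrm{JH}(\sigma(x))\quad\text{whenever}\quad \tilde x=t_{\lambda+\eta_0}\,w\,t_{-\eta_0},\quad w\in W. \tag{3.2}$$

## 4. Predicted Serre weights

This section describes the predicted weights and records the inertial local Langlands correspondence that we need.

### 4.1. $L$-parameters

A *polarized representation* is a rank $n$ representation $\rho$ of $\Gamma_K$, together with a $\Gamma_{\mathbb Q_p}$-invariant perfect alternating form on $\mathrm{Ind}_K^{\mathbb Q_p}\rho$ for which $\rho$ is isotropic. Equivalently, it is an $L$-parameter for $\mathbf U$.

For $a\in\mathbb Z_{(p)}/\mathbb Z$, let $\omega_a$ be the character $g\mapsto g(\varpi_K^a)/\varpi_K^a$ of $I_K$. Put $\tau(x)=\bigoplus_{i=1}^n\omega_{x_i}$.

A tame polarized representation $\bar\rho$ over $\mathbb F$ is *$P$-generic* if $\bar\rho|_{I_K}\cong\overline{\tau(y)}$ for some $y\in\mathfrak a_p$ with $\frac12\ge y_1\ge\dots\ge y_m\ge0$ and $P(y)$ a unit. Any element of $\widetilde Wy$ is a *representative* of $\bar\rho$. Through Section 6, $\bar\rho$ is tame and generic.

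### 4.2. The set $\mathrm W^?$

Let $\mathcal R(F(\lambda))=F((p-2)\eta_0-\lambda)$ be Herzig's operator. Lin's recipe [Lin23, §1] reads
$$\mathrm W^?(\bar\rho)=\mathcal R\Big(\mathrm{JH}\big(\overline{\sigma(y)}\otimes W(\delta)\big)\Big).$$

**Proposition 4.1.** *We have $F(\lambda)\in \mathrm W^?(\bar\rho)$ if and only if some representative $y$ satisfies*
$$py-\lambda-\eta_0\preceq y+\delta. \tag{4.1}$$

*Proof.* Substitute $x''=\eta_0-x'$ in Proposition 3.1. This shows that $F(\lambda)\in\mathcal R(\mathrm{JH}(\sigma(x)))$ if and only if $px''-\lambda-\eta_0\preceq x''$ for some $x''\in\widetilde Wx$. By (3.1), $F(\lambda)$ is therefore predicted if and only if $py-\nu-\lambda-\eta_0\preceq y$ for some representative $y$ and some weight $\nu$ of $W(\delta)$. This condition and (4.1) each force $y$ to be near $\lambda/p$, hence dominant. Now apply Lemma 2.1(2). ∎

**Lemma 4.2.** *Suppose that (4.1) holds.*

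1. *There are a bounded dominant $\xi$ and a permutation $h'$ of $\xi+\eta$ such that $F(\lambda)\in\mathrm{JH}(V_\xi\otimes\sigma(x))$, where $\tilde x=t_{-\bar h'}\tilde y$.*
2. *Define $x_0$ by $\tilde x_0=t_{-\bar\eta}\tilde y$. There is a bounded dominant $\xi$ such that*
$$\mathrm{JH}(\sigma(x_0))\subseteq\mathrm{JH}\Big(V_\xi\otimes\sigma\big(\tfrac{\lambda-\bar\xi}{p-1}\big)\Big).$$

*Proof.* (1) Take $\xi=(N,N,0,\dots,0)$ and $h=\xi+\eta$. Put $h'_i=h_{2i-1}$ and $h'_{i'}=h_{2i}$ for $i\le m$, so that $\bar h'=(1,\dots,1)\equiv\bar\eta\bmod Q$.

Write $\tilde y=t_\mu w$. By (4.1), $\mu-\lambda$ is bounded and congruent to $\bar\eta$ mod $Q$. Hence $\nu=\lambda+\eta_0-w\eta_0-\mu+\bar h'$ is a bounded element of $Q$. Since $m\ge2$, we have $\bar\xi=(N,N,0,\dots,0)$, so $\nu$ is a weight of $V_\xi|_{\mathrm{Sp}_n}$ for a suitable bounded $N$. Conclude by (3.1) and (3.2).

(2) Let $F(\lambda_0)\in\mathrm{JH}(\sigma(x_0))$, and let $g(x_0)$ be the point given by Proposition 3.1. Put $\kappa=\bar g^{-1}(\lambda_0+\eta_0-p\,g(0))$. For $x$ near $y$, the point $g(x)$ satisfies the condition of that proposition for $\lambda_0$ exactly when
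$$\tilde x(y)-\kappa\preceq g(y)-\eta_0.$$
Thus $py-\bar\eta-\kappa\preceq g(y)-\eta_0$. By (4.1) we also have $py-\bar\eta\uparrow y+\lambda$. Lemma 2.1(1) gives $\beta\in Q^+$, necessarily bounded, with $y+\lambda-\beta-\kappa\preceq g(y)-\eta_0$. So $F(\lambda_0)$ occurs in $\sigma((\lambda-\beta)/(p-1))$.

Take $\xi=N\eta$, with $N$ bounded but large enough that every such $\bar\xi-\beta$ is a weight of $V_\xi|_{\mathrm{Sp}_n}$, and apply (3.1). ∎

### 4.3. Inertial local Langlands

**Proposition 4.3.** *Let $x\in\mathfrak a_p$ be $0$-deep. If an irreducible representation $\pi$ of $\mathbf U$ contains $\sigma(x)$, then its parameter restricts to $\tau(x)$ on $I_K$. Conversely, every tempered packet with this restriction has a member containing $\sigma(x)$. The first assertion also holds for any $x=\lambda/(p-1)$, if $\pi$ contains a constituent of $\sigma(x)$.*

*Proof.* The representation $\sigma(x)$ is parabolically induced from a cuspidal representation $\bigotimes\sigma_i\otimes\sigma(x_0)$ of $\prod\mathrm{GL}_{a_i}(\mathbb F_p)\times\mathrm{Sp}_{2b}(\mathbb F_p)$. By [MP96], $\pi$ is a subquotient of a representation induced from $\bigotimes\pi_i\otimes\pi_0$. Here $\pi_i$ is a depth zero cuspidal representation containing $\sigma_i$, and $\pi_0$ is compactly induced from $\sigma(x_0)$. Every such induced representation contains $\sigma(x)$. The local correspondence is compatible with parabolic induction, so it suffices to treat $\pi_0$.

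We use the reducibility points computed by Lust–Stevens [LS20]. Take a conjugate self-dual cuspidal representation of $\mathrm{GL}_k(K)$ whose inertial parameter occurs in $\tau(x_0)$, necessarily with multiplicity one. The two Hecke parameters are $p^{3k/2}$ and $p^{k/2}$. Hence its two conjugate self-dual unramified twists reduce against $\pi_0$ at $1$ and at $1/2$, and exactly one of them is conjugate symplectic. By Mœglin's description of parameters through reducibility points (recalled in [LS20, §1]), the parameter of $\pi_0$ is the sum of these conjugate symplectic twists. It is the only parameter restricting to $\tau(x_0)$. ∎

## 5. Local models

We construct affine charts for the deformation rings and study a function $\Theta$ on them which will measure the slope. The main results are Propositions 5.4 and 5.5.

Fix a bounded, strictly decreasing $h\in\mathbb Z^n$, a bounded integer $c\ge\max|h_i|$, and a bounded $z\in\widetilde W$. Fix also a bounded rational $a\in\mathfrak a$ with $a_i-a_j\notin\mathbb Z$ for $i\neq j$. Only the integer parts of the $a_i-a_j$ matter, so there are finitely many cases.

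### 5.1. Charts

**5.1.1.** Let $t$ be a variable and put $\mathsf E=u^2-t^2$. Consider unitary matrices $B$ such that $\mathsf E^cB^{\pm1}$ are Laurent polynomial matrices with $v_a\ge0$. Such a $B$ defines the self-dual lattice chain
$$\mathcal L^r=B\cdot\{v_a\ge r\}\qquad(r\in\mathbb R).$$
These chains form a bounded part $\mathcal Y$ of the affine Grassmannian of Pappas–Zhu [PZ13] for the Iwahori group scheme of the ramified unitary group. At $t=0$ that Grassmannian is the twisted affine flag variety. Where $t$ is invertible, taking the lattice at $u=t$ identifies it with the affine Grassmannian of $\mathrm{GL}_n$.

Call $B$ *normalized* if the expansion of $\dot z^{-1}B-1$ at $u=\infty$ involves only monomials with $v_a<0$. Normalized matrices form an affine scheme $\mathcal U$ of finite type over $\mathbb Z[1/2][t]$. Give $t$ degree $1$, and give the coefficient of a monomial of $\dot z^{-1}B-1$ degree $-v_a$. This grades $\mathcal O(\mathcal U)$, with all generators in positive degree. Its *origin* is the point $t=0$, $B=\dot z$.

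**Lemma 5.1.** *The map $\mathcal U\to\mathcal Y$ is an open immersion. A chain over a field, with $t=0$, lies in its image if and only if each $\mathcal L^r$ is complementary to the span of the monomials with $v_{z(a)}<r$.*

*Proof.* Extend $\mathcal L^r$ to a vector bundle $\mathcal E^r$ on $\mathbb P^1$ by allowing at $\infty$ only monomials with $v_{z(a)}<r$. Acyclicity of all the $\mathcal E^r$ is an open condition, and at $t=0$ it is the stated one. A normalized $B$ identifies $\mathcal E^r$ with $\mathcal O(-1)^n$.

Conversely, if all $\mathcal E^r$ are acyclic, then $\mathcal L^{-a_i}$ contains a unique vector whose expansion is $\dot ze_i$ plus monomials of smaller valuation. These vectors define maps $\mathcal O(-1)^n\to\mathcal E^r$ of acyclic bundles. The maps are isomorphisms at $\infty$, hence everywhere. So the vectors are the columns of the unique normalized generator of the chain, and uniqueness forces it to be unitary. ∎

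**5.1.2.** Let $A=\mathbb Z[1/(2c)!][s_1,\dots,s_m]$ and $s=\mathrm{diag}(s_i)$, where $s_{i'}=-s_i$. Over $A[t^{\pm1}]$, the lattices at $u=t$ generated by
$$(u/t)^s\,g\,(u-t)^h,\qquad g\in\mathrm{GL}_n\text{ constant}, \tag{5.1}$$
form a closed copy of the flag variety, of dimension $d$. In characteristic zero they are exactly the lattices in relative position $h$ which are stable under $(u-t)(u\partial_u-s)$. Let $\mathcal A$ be the graded coordinate ring of the closure of this locus in $\mathcal U\times\operatorname{Spec}A$.

Put $\Delta_i=(u-t)^{h_i}(-u-t)^{-h_{i'}}$, so that $\Delta=\mathrm{diag}(\Delta_i)$ is unitary. Multiply the leading $j\times j$ minor of $B^{-1}$ by $\Delta_1\cdots\Delta_j$, take the polynomial part, and let $\Theta_j$ be its value at $u=0$. Then $\Theta=\Theta_1\cdots\Theta_m$ is a homogeneous function on $\mathcal U$. If $t$ is invertible and $B$ has relative position $h$, the product is already a polynomial, and
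$$\Theta_j=\prod_{i\le j}(-t)^{\bar h_i}(B^{-1})_{ii}(0). \tag{5.2}$$

### 5.2. An interpolation problem

**5.2.1.** In §5.2.1 only, $n$ is any positive integer. Divide a set of $n$ indices into singletons and pairs. To a singleton attach $s_i=s$ and $f_i=e^{bu}$. To a pair attach $s_\pm=\pm s$ and $f_\pm=e^{bu\pm b'u^2}$. The variables $s,b,b'$ of different parts are independent over $\mathbb Q$.

Take integers $\mu_i$ and $\ell_1\ge\dots\ge\ell_n$. Let $L_k=\ell_1+\dots+\ell_k$, and let $M_k$ be the sum of the $k$ largest $\mu_i$. Assume $M_k\le L_k$ for all $k$, and $M_n=L_n$. Consider the system
$$\sum_i s_i^{\,j-1}f_iP_i\equiv0\pmod{u^{\ell_j}}\qquad(1\le j\le n) \tag{5.3}$$
in Laurent polynomials $P_i$ of degree $<\mu_i$. It is *regular* if its only solution is zero. Adding one integer to all the $\ell_j$ and $\mu_i$ changes nothing. When they are all positive, solutions are polynomials and the system is square.

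If $M_k=L_k$, the system splits into two *blocks*. One consists of a set $S$ of $k$ indices with the largest $\mu_i$, together with $\ell_1,\dots,\ell_k$. The other consists of the remaining data. A pair which is separated is treated as two singletons, by specializing $b'=0$.

The system is regular if both blocks are. Indeed, combining the congruences according to the polynomials $X^{j-1}\prod_{i\in S}(X-s_i)$ gives the second block, up to rescaling the unknowns. So $P_i=0$ for $i\notin S$, and then the first block applies.

Call the system *irreducible* if $M_k<L_k$ for $0<k<n$. Call a pair *even* if $\mu_++\mu_-$ is even, and assume that every even pair has sum zero. An irreducible system is *good* if either

- some index lies in no even pair; or
- $\ell_j+\ell_{n+1-j}=0$ for all $j$, and $L_{n/2}-M_{n/2}$ is even.

**Lemma 5.2.** *A good irreducible system is regular.*

*Proof.* We use the following fact.

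(∗) If $V$ is an $e$-dimensional space of power series mod $u^N$ in characteristic zero, then for generic $b$ the top $e$ coefficients are independent on $e^{bu}V$.

Indeed, the coefficient of $u^{N-1}$ in $e^{bu}f$ is a polynomial in $b$ which determines $f$, and the lower coefficients are its derivatives. So the relevant determinant is a non-zero Wronskian.

We induct on $n$ by removing one part, chosen to be an even pair if there is one. Suppose first that it is a pair, with $\mu_+\ge\mu_-$ and sum $\Sigma$. In Steps 1 and 2 we shift all the integers to be positive, and put $\ell_j=0$ for $j>n$.

*Step 1: ranks.* Let $r_k$ be the rank of the conditions with $j>k$ on $(P_+,P_-)$ alone. We claim that
$$r_k=\min(\Sigma,\ \ell_{k+1}+\mu_-,\ \ell_{k+1}+\ell_{k+2})-\epsilon_k.$$
Here $\epsilon_k=1$ if $\ell_{k+1}+\ell_{k+2}=\Sigma$ is even and $\ell_{k+1}-\mu_+$ is positive and odd, and $\epsilon_k=0$ otherwise.

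Only $j=k+1,k+2$ matter, and $e^{bu}$ cancels. Separating even and odd powers of $u$ gives two systems in $v=u^2$, each of the form
$$e^{2b'v}P_++P_-\equiv0\bmod v^{l_1},\qquad e^{2b'v}P_+-P_-\equiv0\bmod v^{l_2},\qquad \deg P_\pm<m_\pm.$$
The numbers $(l_1,l_2,m_\pm)$ are the halves of $(\ell_{k+1},\ell_{k+2},\mu_\pm)$, all rounded up in one system and all rounded down in the other. The congruences say that $v^{l_2}$ divides $P_\pm$, and impose one further congruence mod $v^{l_1-l_2}$. By (∗), the rank is $\min(m_++m_-,\,l_1+m_-,\,l_1+l_2)$.

Rounding preserves the comparison of the middle term with each of the others. So the two minima are attained at a common term, unless the first and third terms compare strictly in opposite ways. That requires $\ell_{k+1}+\ell_{k+2}=\Sigma$, with both $\ell$'s of one parity and both $\mu$'s of the other. In this case the middle term is minimal in both systems if $\ell_{k+1}<\mu_+$, and the total rank is $\Sigma-1$ if $\ell_{k+1}>\mu_+$. This proves the claim.

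The claim settles the case $n=2$. For $n>2$, irreducibility gives $\epsilon_0=\epsilon_{n-2}=0$ and $r_0=\Sigma$.

*Step 2: the leading term.* Index the equations by $(j,k)$, for the coefficient of $u^k$ in the $j$th congruence. Expand the determinant along the unknowns of the chosen pair, and replace its variables $(b,b')$ by $(\theta b,\theta^2b')$. Up to a common factor, the minor attached to a set $Z$ of equations has bidegree $\sum_{(j,k)\in Z}(j-1,k)$ in $(s,\theta)$.

The sets $Z$ with non-zero minor are the bases of a matroid, whose elements have distinct weights in the lexicographic order. Hence the greedy basis is the unique one of maximal bidegree. It takes $r_{j-1}-r_j$ equations from the $j$th congruence. These are the ones with largest $k$, by (∗), because the solution space of the later congruences does not depend on $b$.

Its complementary minor is therefore the determinant of the system for the remaining indices, with moduli $\ell'_j$ having partial sums
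$$L'_k=\min(L_k,\ L_{k+1}-\mu_+,\ L_{k+2}-\Sigma)-\epsilon_k\qquad(0\le k\le n-2).$$
It suffices to show that this smaller system is regular.

*Step 3: the smaller system.* Undo the shift. The minimum above is concave in $k$. For $0<k<n-2$ it strictly exceeds $M'_k$, since
$$M'_k\le\min(M_k,\ M_{k+1}-\mu_+,\ M_{k+2}-\Sigma).$$

Suppose all $\epsilon_k$ vanish, so that the smaller system is irreducible. If the original has an index in no even pair, so does the smaller one, by our choice of part. Otherwise $\Sigma=0$ and $L'_k=L'_{n-2-k}$. The middle difference $L_{n/2}-M_{n/2}$ then drops by $\max(0,\ell_{n/2}-\mu_+)$, which is even because $\epsilon_{n/2-1}=0$. In both cases the smaller system is good.

Suppose $\epsilon_k=1$. Then $\Sigma=0$ and $\ell_{k+1}>0>\ell_{k+2}$, which determines $k$. We get the decreasing sequence
$$\ell'=(\ell_1,\dots,\ell_{k-1},\ \ell_k-1,\ \ell_{k+3}+1,\ \ell_{k+4},\dots,\ell_n).$$
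If the smaller system is irreducible, it is good as before; in the symmetric case the drop is the even number $\ell_{n/2}-\mu_++1$. Otherwise it splits at $k$ into two irreducible blocks. A union of even pairs has size at least $2$ and sum zero. But a first block of size at least $2$ has positive sum, and such a second block has negative sum. So both blocks are good.

Finally, if the removed part is a singleton of degree bound $\mu$, the same argument gives $r_k=\min(\mu,\ell_{k+1})$ and $L'_k=\min(L_k,L_{k+1}-\mu)$. The smaller system is irreducible and has no even pair. ∎

**5.2.2.** We return to $n=2m$, with the pairs $\{i,i'\}$.

**Proposition 5.3.** *Let $x$ be dominant, $x'\preceq x$ and $r\in\mathbb R$. Then (5.3) is regular for $\ell_j=\lceil r+x_j\rceil$ and $\mu_i=\lceil r+x'_i\rceil$.*

*Proof.* Permuting the variables, we may take $x'$ dominant, so that $x'\uparrow x$. All the sums $\mu_i+\mu_{i'}$ and $\ell_j+\ell_{j'}$ lie in $\{\lceil2r\rceil,\lceil2r\rceil+1\}$. After adding an integer to $r$, the even element of this set is $0$.

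A reflection acts on the vector of ceilings by the same formula as on the point. Each step of a chain from $x'$ to $x$ therefore moves non-negative amounts from later coordinates to earlier ones. Hence $M_k\le L_k$ and $M_n=L_n$.

It remains to see that each irreducible block is good. A block made of even pairs is a middle interval $[k+1,n-k]$, and $\ell$ has sum zero on it. The non-zero sums $\ell_j+\ell_{j'}$ all have the same sign, so they vanish on this interval.

The partial sums at $k$ and $n-k$ are constant along the chain. So each step either fixes the middle coordinates, or acts on them by an affine reflection of the smaller symplectic root system. Such a reflection changes an antisymmetric integer vector by an element of the root lattice, and preserves the parity of the sum of its first half. The block is therefore good, and Lemma 5.2 applies. ∎

### 5.3. The ordinary locus

Call $a$ *restricted* if $0<\langle a,\alpha^\vee\rangle<1$ for all simple roots $\alpha$.

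**Proposition 5.4.** *Suppose $a$ is restricted and $z(a)-\bar h+\delta\preceq a+\delta$. Then $\Theta$ is not nilpotent in $(\mathcal A/t)\otimes_A\mathbb Q(s)$.*

*Proof.* Given polynomials $g_1,\dots,g_m$ with $g_m$ even, let $X$ be the element of the unitary Lie algebra supported on the superdiagonal with
$$X_{i,i+1}=\frac{\Delta_i}{\Delta_{i+1}\mathsf E}\,u\,g_i\quad(i<m),\qquad X_{m,m+1}=\frac{\Delta_m}{\Delta_{m+1}\mathsf E}\,u^2g_m .$$
Its entries are polynomials because $h$ is strictly decreasing, and $v_a(X)>0$ because $a$ is restricted.

Let $\hbar$ be a new variable. Solving coefficient by coefficient, the equation
$$\hbar\,u\partial_u\mathsf n-s\mathsf n+\mathsf ns=\mathsf nX$$
has a unique upper unipotent polynomial solution over $\mathbb Q(s,\hbar)$. It is regular at $\hbar=0$, has $v_a\ge0$, and is unitary by uniqueness.

Put $B=\mathsf n\Delta$. In the basis $B$, the connection $\hbar u\partial_u-s$ has matrix $\Delta^{-1}(X-s)\Delta+\hbar u\Delta^{-1}\partial_u\Delta$, which has a simple pole at $u=t$. So for $t\hbar\ne0$ the chain of $B$ is of the form (5.1), with parameter $s/\hbar$.

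Where this family meets $\mathcal U$, the normalized matrix is $Bg$ with $v_a(g^{\pm1})\ge0$. Then $\Theta$ is a product of the units $g_{ii}(0)^{-1}$. It thus suffices to show that the family meets $\mathcal U$ at $t=0$. By openness we may check this at $\hbar=0$.

Let $\gamma=\bar h-\delta$ and $f=\mathrm{diag}(f_i)$. Take $g_i=f_{i+1}/f_i$, truncated at an order high enough not to affect the chain. At $t=\hbar=0$ we obtain
$$X=u^\gamma f^{-1}X_0fu^{-\gamma},\qquad \mathsf n=u^\gamma f^{-1}\mathsf n_0fu^{-\gamma},$$
where $X_0$ is a constant regular nilpotent superdiagonal matrix and $\mathsf n_0^{-1}s\,\mathsf n_0=s-X_0$. Hence
$$\mathcal L^r=u^\gamma f^{-1}\mathsf n_0\,\{v_{a+\delta}\ge r\}.$$

The relation $\mathsf n_0^{-1}s=(s-X_0)\mathsf n_0^{-1}$ shows that the $j$th row of $\mathsf n_0^{-1}$ is a non-zero multiple of its first row times $\prod_{l<j}(s-s_l)$. In particular the first row has no zero entry. After triangular row operations and a rescaling of the unknowns, the criterion of Lemma 5.1 becomes the regularity of (5.3) for $x=a+\delta$ and $x'=z(a)-\gamma$. This is Proposition 5.3. ∎

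### 5.4. Completed local rings

The next argument follows [LLLM23, §3].

**Proposition 5.5.** *Suppose $\mathcal A\ne0$. There is a non-zero $P_0\in A$ with the following property. Specialize $t$ to $\varpi_K$ and $s$ to a point of $\mathcal O^m$ at which $P_0$ is a unit, and let $\widehat{\mathcal A}$ be the completion at the origin. Then, for $\mathcal O$ large enough, there is a finite map $\widehat{\mathcal A}\to\widehat{\mathcal A}'$ to an $\mathcal O$-flat normal local domain of dimension $1+d$, which is an isomorphism after inverting $p$. Under the hypotheses of Proposition 5.4, $\Theta$ has arbitrarily small valuation at $\overline{\mathbb Z}_p$-points of $\widehat{\mathcal A}$.*

*Proof.* Let $\mathcal A'$ be the normalization of $\mathcal A[t^{1/e}]$. By Abhyankar's lemma, we can choose $e$ so that $\mathcal A'/t^{1/e}$ is reduced over $\mathbb Q(s)$. After inverting some $P_0$, this quotient is flat over $A$ with geometrically reduced fibres. If Proposition 5.4 applies, we may also arrange that $\Theta$ is non-nilpotent in every fibre.

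The locus $t\ne0$ is open in a flag variety, so normalization does not change it, and $\mathbb Q(s)$ is algebraically closed in its function field. The ring $\mathcal A'$ is non-negatively graded. Its degree zero part is finite over $A$, hence equals $A$. So there is a single point above the origin.

The specialization of $\mathcal A'$ is $\mathcal O$-flat, with smooth generic fibre and reduced special fibre. It is therefore normal, and we let $\widehat{\mathcal A}'$ be its completion at that point.

A non-nilpotent homogeneous $\Theta$ stays non-nilpotent in $\widehat{\mathcal A}'/\varpi$. If its valuation were bounded away from zero, some $\Theta^k/\varpi$ would be bounded by $1$ at all points. It would then lie in $\widehat{\mathcal A}'$ by [dJ95, Thm. 7.4.1], a contradiction. ∎

## 6. Local deformations

We now compare these charts with Galois deformation rings. From here on $t=\varpi_K$.

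A potentially semistable polarized lift of $\bar\rho$ has *type $(h,x)$* if its Hodge–Tate weights at the fixed embedding are $h$ and its inertial type is $\tau(x)$. Both $h$ and $x$ are assumed bounded. Let $R^{h,x}$ be the $\mathcal O$-flat framed deformation ring of potentially crystalline polarized lifts of this type. It is reduced, and is either zero or equidimensional of dimension $1+n^2+d$ [BG19, §3.3].

### 6.1. Kisin modules

Let $\mathcal M$ be the étale $\varphi$-module of a polarized lift, formed with respect to $K_\infty=K(\varpi_K^{1/p^\infty})$, with $\varphi(u)=u^p$. The alternating form on the induced representation gives $\mathcal M$ a $\varphi$-equivariant form which is skew-hermitian for $u\mapsto-u$.

Suppose the lift has type $(h,x)$, and pass to a tame extension over which it is semistable. By [Kis06], its $\varphi$-module there contains a unique lattice $\mathfrak M$ of finite height. On $\mathfrak M$, Frobenius and its inverse have poles of order at most $c$ along $\mathsf E$. By uniqueness $\mathfrak M$ is stable under the descent datum and is self-dual (compare [KM22, §5]). The descent datum has type $\tau(x)$.

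Thus $\mathcal M$ has a basis $(e_i)$ such that the $u^{x_i}e_i$ form a basis of $\mathfrak M$. Writing $\dot x$ for the lift of $\tilde x$, the matrix of $\varphi$ is
$$\Phi=B^{-1}\dot x^{-1},\qquad v_x(\mathsf E^cB^{\pm1})\ge0. \tag{6.1}$$
If $x$ is $0$-deep, we can rescale the basis so that its Gram matrix is $Jg$ with $v_x(g-1)>0$. Extracting a square root of $g$ makes the Gram matrix $J$. Then $B$ is unitary.

**Lemma 6.1.** *Suppose that the $\varphi$-module of $\bar\rho$, over an extension of $\mathbb F$, has a basis in which (6.1) holds. Then $\bar\rho$ has a representative $y$ near $x$, and the valuation $v_x$ does not depend on the basis. Moreover $B=\dot zg$, where $z=\tilde x^{-1}\tilde y$ and $v_x(g^{\pm1})\ge0$.*

*Proof.* This is the usual contraction argument for Kisin varieties. Given a valuation $\nu$ with orthogonal basis $(e_i)$, let $\varphi\nu$ be the valuation with orthogonal basis $(\varphi e_i)$ and values $p\nu(e_i)$. Any two valuations have a common orthogonal basis, so $\varphi$ multiplies their sup-distance by $p$.

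Since $\bar\rho$ is tame, there is a fixed valuation $\nu_0$, whose jumps mod $\mathbb Z$ are the $-y_i$. By (6.1), $v_x$ is within $2c$ of $\varphi v_x$. Hence it is within $2c/(p-1)$ of $\nu_0$.

As $y$ is deep, $v_x$ and $\nu_0$ have the same lattice chain. So $\nu_0=v_y$ in the given basis, for a unique representative $y$ near $x$, and $\nu_0$ determines $v_x$. Finally, the equation $\varphi v_y=v_y$ says that $\dot y^{-1}\dot xB$ preserves $v_y$. ∎

**Corollary 6.2.** *If $\bar\rho$ has a lift of type $(h,x)$, then it has a representative $y$ near $x$, and*
$$\tilde x^{-1}\tilde y(y)\uparrow y+\bar h.$$

*Proof.* By Lemma 6.1, $x$ is deep. The matrix $B$ defines an $\mathcal O$-point of $\mathcal Y$ with generic relative position $h$ and reduction $\dot z$. The special fibre of the closure of this Schubert cell is the union of the cells indexed by $\mathrm{Adm}(\bar h)$ [PZ13, Thm. 9.3]. Every $\bar h$-admissible alcove lies in the obtuse cone below the translate of the base alcove by $\bar h$ [HH17]. This is the stated relation. ∎

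### 6.2. Deformation rings

Suppose $x=\chi/(p-1)$ is $0$-deep. Let $\alpha_i\in R^{h,x}[1/p]$ be the eigenvalue of $\mathrm{Art}(\varpi_K)$ on the $\omega_{x_i}$-eigenline of the Weil–Deligne representation. Put
$$\Theta^{\rm Gal}=\prod_{j\le m}\prod_{i\le j}\varpi_K^{\bar h_i}\alpha_i .$$

**Theorem 6.3.** *If $R^{h,x}\ne0$, then it is an integral domain, and remains so when $\mathcal O$ is enlarged. Suppose in addition that $F(\lambda)\in\mathrm W^?(\bar\rho)$, $h=\xi+\eta$ and $x=(\lambda-\bar\xi)/(p-1)$. Then $\Theta^{\rm Gal}$ has arbitrarily small valuation at $\overline{\mathbb Z}_p$-points of $R^{h,x}$.*

*Proof.* Let $R=R^{h,x}$, and let $y,z$ be as in Lemma 6.1. We use Section 5 with $s=x$ and with $a$ defining the same lattice chain as $x$.

*Step 1: a universal Kisin module.* By [Kis08, §1], lattices of bounded height form a projective $R$-scheme with the same generic fibre as $\operatorname{Spec}R$. The descent datum and duality act trivially on this generic fibre, hence on its closure. By Lemma 6.1, the closed fibre of the closure has a single geometric point. So the closure is $\operatorname{Spec}R'$, with $R'$ local, finite over $R$, and $R'[1/p]=R[1/p]$.

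Let $R''$ classify in addition a basis as in §6.1, modulo changes of basis with $v_x(g-1)>0$, lifting a fixed one. It is a power series ring in $m$ variables over $R'$. By Lemma 5.1, the universal matrix is $B=B^\circ g$ with $B^\circ\in\mathcal U(R'')$. Let $g_0\in\mathbb G_m^m(R'')$ be the diagonal constant term of $g$.

*Step 2: the monodromy condition.* Let $x$ be $N$-deep, and write $u^x=\mathrm{diag}(u^{x_i})$. The matrix of Frobenius on $\mathfrak M$ is $C=u^{-x}\Phi u^{px}$. The exponents of its entries lie in the sets $x_i-x_j+\mathbb Z$, so $C\equiv C(0)\bmod u^{N/p}$. Put
$$Y=\lim_k\varphi(C)\cdots\varphi^k(C)\,C(0)^{-k}.$$
At each characteristic zero point, $Y$ gives the horizontal frame of $\varphi^*\mathfrak M$. In that frame the lattice $\mathfrak M$ at $u=t$ is the one defined by the Hodge filtration [Kis06, §1.2].

The matrix $w'=u^{-x}\dot x^{-1}u^{px}$ is constant and monomial. It follows that the lattice of $B^\circ$ at $u=t$ is $Y'$ times a lattice (5.1), where $Y'=u^xw'Yw'^{-1}u^{-x}$.

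Now $Y$ is the product over $k\ge1$ of the conjugates of $\varphi^k(C)C(0)^{-1}$ by $C(0)^{k-1}$. The $k$th factor differs from $1$ by $p^{-O(k)}u^{Np^{k-1}}$ times an integral series in roots of $u$ and in $u^{2p}/p$. So the Taylor coefficients of $Y'-1$ at $u=t$, up to order $2c$, lie in $t^{N-O(1)}R''$.

Regard these coefficients as variables. Over $A[t^{\pm1}]$, the condition just obtained is closed on $\mathcal U\times\{Y'\}$, and its fibre at $Y'=1$ is $\operatorname{Spec}\mathcal A[1/t]$. It holds over the reduced ring $R''[1/p]$. Clearing a bounded power of $t$, we find that $B^\circ$ satisfies the equations of $\mathcal A$ modulo $t^{N-O(1)}$.

Since $\mathcal A[1/t]$ is smooth, Elkik's lemma [Elk73, Lemme 1] gives an exact solution congruent to $B^\circ$ mod $t$, provided $N$ is large in terms of $n$. Together with $g_0$, it defines a map
$$\widehat{\mathcal A}[[T_1,\dots,T_m]]\longrightarrow R''. \tag{6.2}$$

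*Step 3: the relative tangent space has dimension at most $n^2$.* A relative tangent vector has $B^\circ$ and $g_0$ constant. So $\Phi=(1+\epsilon Y_1)\bar\Phi$ with $v_y(Y_1)>0$. The operator $Z\mapsto\bar\Phi\varphi(Z)\bar\Phi^{-1}$ multiplies $v_y$ by $p$. Hence a unique change of basis $1+\epsilon Z$ with $v_y(Z)>0$ makes $\Phi$ constant, and it is unitary by uniqueness.

This trivializes the restriction of the deformation to $\Gamma_{K_\infty}$. Comparing with the framing gives an element of $\mathfrak{gl}_n(\mathbb F)$, which depends linearly on the tangent vector. Suppose it vanishes, so that the corresponding cocycle vanishes on $\Gamma_{K_\infty}$.

Over an unramified extension of degree prime to $p$, $\mathrm{ad}\,\bar\rho$ is a sum of characters, none of them cyclotomic. For such characters, restriction to $\Gamma_{K_\infty}$ is injective on $H^1$ [GLS15, Lem. 5.4.2]. It is bijective on $H^0$ by tameness, so the cocycle is zero. The form, the lattice and the basis are constant as well, so the tangent vector is zero.

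*Step 4: conclusion.* By Step 3, (6.2) extends to a surjection from a power series ring in $m+n^2$ variables over $\widehat{\mathcal A}$. After inverting $p$, the source is a domain of dimension $d+m+n^2$ by Proposition 5.5. The target has the same dimension, so the map is an isomorphism after inverting $p$. Hence $R$ is a domain.

In the second situation $x$ is restricted, and
$$z(y)-\bar h+\delta=py-\lambda-\eta_0.$$
So Proposition 5.4 applies, by (4.1). By (5.2), $\Theta^{\rm Gal}$ is a unit times $\Theta(B^\circ)$, which is congruent mod $t$ to the image of $\Theta$ under (6.2). Now use the last assertion of Proposition 5.5. ∎

### 6.3. Diagonalizable lifts

**Lemma 6.4.** *Let $y$ be a bounded representative of $\bar\rho$, let $h'$ be a permutation of $h$, and put $\tilde x=t_{-\bar h'}\tilde y$. Then $\bar\rho$ has a potentially diagonalizable polarized lift of type $(h,x)$.*

*Proof.* The representation $\bar\rho$ is a sum of distinct irreducibles, each induced from a character $\bar\psi$ of an unramified extension $K'/K$. We lift each $\bar\psi$ to the product $\psi$ of a crystalline character and a tame character of finite order.

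Its labelled Hodge–Tate weights are indexed by the inertial eigenlines and the two embeddings of $K$. Assign $h'_i$ and $-h'_{i'}$ to the $i$th line. With $\tilde y=t_\mu w$, we choose the labelling so that the crystalline part reduces to $\overline{\tau((p-w)^{-1}\bar h')}$ on inertia. The inertial type is then $\tau(x)$.

Summands exchanged by conjugate duality are given conjugate dual lifts. For a self-dual summand, $\bar\psi\bar\psi^{\iota}=1$ for an involution $\iota$ of $K'$. Then $\psi\psi^\iota$ has weights zero, tame type and trivial reduction, so it is unramified. Dividing $\psi$ by its square root makes it trivial. The induced lift then carries a polarization, whose sign is determined mod $p$. Rescaling on each summand makes the form lift the given one.

The lift becomes a sum of crystalline characters over a finite extension. ∎

## 7. Global applications I

After recalling the link between modular weights and automorphic lifts, we prove weight elimination. We assume from now on the hypotheses of Theorem 1.1.

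### 7.1. Algebraic automorphic forms

For $v\mid p$, identify $\mathbf G(F_v^+)$ with the group $\mathbf U$ for $K=F_v$, and put $\mathcal K_p=\prod_{v\mid p}\mathcal K$. Symbols such as $\lambda,\xi,x$ now denote tuples indexed by $v\mid p$. For a compact open subgroup $U$ with $U_p\subseteq\mathcal K_p$ and a $U_p$-module $V$, set
$$S(U,V)=\{f:\mathbf G(F^+)\backslash\mathbf G(\mathbb A^\infty_{F^+})\to V\ :\ f(gk)=k_p^{-1}f(g)\text{ for }k\in U\}.$$
Since $[F(\zeta_p):F]\ge(p-1)/2>n$, the group $\mathbf G(F^+)$ has no $p$-torsion. So $S(U,-)$ is exact.

Let $\mathfrak m$ be the maximal ideal attached to $\bar r$ in the Hecke algebra at good split places. We say that $\bar r$ is *modular of weight $V$* if $S(U^p\mathcal K_p,V^\vee)_{\mathfrak m}\ne0$ for some $U^p$. It is *modular* if it has such a weight.

An *automorphic lift* is a lift $r$ of $\bar r$ attached to a regular algebraic, conjugate self-dual, cuspidal representation of $\mathrm{GL}_n(\mathbb A_F)$. It satisfies local–global compatibility at all finite places (see [BLGGT14, §2.1] and [Car14]). By [BC11], $\mathrm{Ind}_F^{F^+}r$ has an alternating form with multiplier $\varepsilon^{1-n}$ for which $r$ is isotropic.

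Choose a crystalline character $\theta$ of $\Gamma_{F_v}$ with Hodge–Tate weights $(1,0)$ and with transfer $\varepsilon$. Then $r|_{\Gamma_{F_v}}\otimes\theta^{n-1}$ is polarized in the sense of §4.1. Types and genericity always refer to this twist. With $\bar\rho_v=\bar r|_{\Gamma_{F_v}}\otimes\bar\theta^{n-1}$, we set
$$\mathrm W^?(\bar r)=\bigotimes_{v\mid p}\mathrm W^?(\bar\rho_v).$$

**Lemma 7.1.** *Let $x$ be $0$-deep. Then $\bar r$ has an automorphic lift of type $(\xi+\eta,x)$ if and only if $\mathrm{JH}(V_\xi\otimes\sigma(x))$ meets $\mathrm W_{\rm mod}(\bar r)$. The "if" direction also holds for any $x=\lambda/(p-1)$.*

*Proof.* By exactness, the second condition holds if and only if some automorphic representation $\pi$ of $\mathbf G$ belonging to $\mathfrak m$ has $\pi_\infty\cong V_\xi$ and $\mathrm{Hom}_{\mathcal K_p}(\sigma(x),\pi_p)\ne0$. As $\bar r$ is irreducible, the base change of $\pi$ is cuspidal. For a cuspidal base change, the automorphic representations of $\mathbf G$ are exactly the products of members of the corresponding local packets [KMSW14, Thm. 1.7.1]. Now apply Proposition 4.3. ∎

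(Only the case of generic parameters on pure inner forms is used, which is the case proved in [KMSW14]. For the results on which that work depends, see [AGIKMS24] and [HD26].)

### 7.2. Weight elimination

**Theorem 7.2.** *We have $\mathrm W_{\rm mod}(\bar r)\subseteq\mathrm W^?(\bar r)$.*

*Proof.* Let $F(\lambda)$ be modular. It occurs in the principal series $\sigma(\lambda/(p-1))$. By Lemma 7.1 and Corollary 6.2, each $\bar\rho_v$ has a representative $y$ near $\lambda/p$.

Choose $w$ so that $v_0=w^{-1}(py-\lambda-\eta_0)$ is dominant, and let $x$ be as in (3.2). Then there is a lift of type $(\eta,x)$, and Corollary 6.2 gives
$$\eta_0+v_0=\tilde x^{-1}\tilde y(y)\uparrow y+\bar\eta.$$
Hence $v_0\uparrow y+\delta$. Both points are dominant, so (4.1) holds. ∎

## 8. Global applications II

We bound slopes in terms of modular weights, transfer the bound to deformation rings by patching, and deduce weight existence.

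### 8.1. The $U_p$-operator

Let $F(\lambda)\in\mathrm W^?(\bar r)$, let $\xi$ be bounded and dominant, and put $\chi=\lambda-\bar\xi$, $x=\chi/(p-1)$ and $h=\xi+\eta$. Let $I\subset\mathcal K_p$ be the upper triangular Iwahori subgroup. Let $N_0$ be its upper unipotent subgroup, and let $N_1\subset N_0$ be the kernel of reduction. At each $v\mid p$ put
$$\zeta=\mathrm{diag}(\varpi_K^m,\dots,\varpi_K,\bar\varpi_K^{-1},\dots,\bar\varpi_K^{-m}).$$
On $S=S(U^pI,V_\xi^\vee\otimes\chi^{-1})_{\mathfrak m}$, define
$$(\mathsf Uf)(g)=\xi(\zeta)\sum_{b\in N_0/\zeta N_0\zeta^{-1}}b\zeta\cdot f(gb\zeta).$$

Since $\chi$ is regular, each contributing $\pi_p$ is a principal series, induced from a character $\psi$ extending $\chi$, and has a one-dimensional $(I,\chi)$-eigenspace. There $\mathsf U$ acts by $\xi(\zeta)\delta_B^{-1/2}(\zeta)\psi(\zeta)$, where $\delta_B$ is the modulus character. At each place $\delta_B^{-1/2}(\zeta)=\prod_{j\le m}\prod_{i\le j}p^{\bar\eta_i/2}$. By local–global compatibility, $\mathsf U$ therefore acts as a constant unit times $\Theta_p=\prod_{v\mid p}\Theta_v^{\rm Gal}$.

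**Lemma 8.1.** *If $F(\lambda)$ is not modular, then $\mathsf U^2S\subseteq\varpi S$ for every $U^p$.*

*Proof.* We begin with Hida's weight-independence argument. Modulo $\varpi$, the operator $\xi(\zeta)\zeta$ projects $V_\xi^\vee$ onto its lowest weight line, with $I$-stable kernel $V'$. So $\mathsf U$ kills the forms valued in $V'\otimes\chi^{-1}$. The quotient of $S/\varpi$ by these forms is $S(U^pI,\lambda^{-1})_{\mathfrak m}$, and it suffices to show that $\mathsf U$ vanishes there.

Regard $f$ in this quotient as a mod $p$ form of infinite level at $p$. Put $f'=\sum_{b\in N_1/\zeta N_0\zeta^{-1}}b\zeta f$. The opposite Iwahori subgroup acts on $f'$ through $\lambda$, and $\mathsf Uf=\sum_{b\in N_0/N_1}bf'$.

Thus $f'$ generates a quotient of a principal series of $\prod_v\mathrm{Sp}_n(\mathbb F_p)$, and $\mathsf Uf$ generates the image of the intertwining operator attached to $w_0$. In the principal series that image is irreducible [CL76]. Its highest weight is $\lambda$ modulo $p-1$, so it is $F(\lambda)$, because $\lambda/p$ is deep. Since $F(\lambda)$ is not modular, $\mathsf Uf=0$. ∎

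### 8.2. Patching

**Proposition 8.2.** *In the situation of §8.1, if $\mathrm{JH}(V_\xi\otimes\sigma(x))$ contains a modular weight, then $F(\lambda)$ is modular.*

*Proof.* By hypothesis $S\ne0$ for some $U^p$. Since $p\ge2(n+1)$, the group $\bar r(\Gamma_{F(\zeta_p)})$ is adequate. We apply Taylor–Wiles–Kisin patching to $S$, as in [Tho12]. The auxiliary primes split in $F$. Non-split places enter only through the dimensions of their deformation rings and the presentation of the global ring over the local ones. These are supplied by [BG19, §§3–4]; compare [KM22, §7].

We obtain a non-zero finite module $M_\infty$ over a power series ring $R_\infty$ over $R_p\widehat\otimes R^p$. Here $R_p=\widehat\bigotimes_{v\mid p}R_v^{h,x}$, and $R^p$ is the product of the $\mathcal O$-flat framed deformation rings at the other bad places. The support of $M_\infty$ is a union of components of $\operatorname{Spec}R_\infty$. By Theorem 6.3, $R_p$ is geometrically irreducible. So the support surjects onto $\operatorname{Spec}R_p$.

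Suppose $F(\lambda)$ is not modular, and choose $k$ with $f=p^k\Theta_p\in R_p$. The modules being patched are framed duals of direct summands of spaces like $S$, cut out by operators away from $p$. By Lemma 8.1, each such module $M$ satisfies $f^2M\subseteq p^{2k}\varpi M$. This inclusion passes to their finite quotients, and then to the limit $M_\infty$.

Hence $\Theta_p^2$ is divisible by $\varpi$ at every $\overline{\mathbb Z}_p$-point of the support, and so at every such point of $R_p$. This contradicts Theorem 6.3. ∎

### 8.3. Weight existence

**Theorem 8.3.** *We have $\mathrm W^?(\bar r)\subseteq\mathrm W_{\rm mod}(\bar r)$.*

*Proof.* We first produce a potentially diagonalizable automorphic lift. Take any modular weight; it is predicted, by Theorem 7.2. By Lemmas 4.2(1) and 7.1, $\bar r$ has an automorphic lift of a type to which Lemma 6.4 applies. By Theorem 6.3, at each $v\mid p$ this lift lies on the same component as a potentially diagonalizable one. So it is potentially diagonalizable.

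Now let $F(\lambda)\in\mathrm W^?(\bar r)$, and let $x_0$ be as in Lemma 4.2(2). Lemma 6.4 gives potentially diagonalizable polarized local lifts of type $(\eta,x_0)$.

We invoke the change of weight theorem of [BLGGT14, §4], extended to non-split places in [BG19, §5]. Its hypotheses are that $p\ge2(n+1)$, $\zeta_p\notin F$, $\bar r|_{\Gamma_{F(\zeta_p)}}$ is irreducible, and $\bar r$ has a potentially diagonalizable automorphic lift. It then provides an automorphic lift on the components of any given regular potentially diagonalizable polarized lifts above $p$.

Thus $\bar r$ has an automorphic lift of type $(\eta,x_0)$. By Lemma 7.1, $\mathrm{JH}(\sigma(x_0))$ contains a modular weight. By Lemma 4.2(2), Proposition 8.2 applies, and $F(\lambda)$ is modular. ∎

Only finitely many Hodge types, shapes and alcoves have been used, all bounded in terms of $n$. A single polynomial $P$ therefore enforces every genericity condition above, and Theorems 7.2 and 8.3 give our main result.

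**Corollary 8.4.** *Under the hypotheses of Theorem 1.1, $\mathrm W^?(\bar r)=\mathrm W_{\rm mod}(\bar r)$.*
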